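\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\HH}{\mathbb{H}^n}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Log-concave mass transfer in hyperbolic space]{Regularity and contraction for log-concave mass transfer in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The distance squared cost on hyperbolic space violates the Ma--Trudinger--Wang condition. We show that Caffarelli's contraction theorem holds there nevertheless. If $b\geq n+1$ and $\nabla^2W\geq b+2(n-1)$, then the optimal map from a suitably centered density $(\cosh r)^{-b}$ to $e^{-W}$ is $1$-Lipschitz, and is a smooth diffeomorphism when $W$ is smooth. If the centers of the two measures are at distance $D$, convexity of order $be^{2D}$ suffices, and below this order the map can be discontinuous. We also obtain regularity for complete Gaussians.
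\end{abstract}

\maketitle

\section{Introduction}

We study optimal maps between log-concave measures on hyperbolic space $\HH$, $n\geq2$, for the cost $c=d^2/2$. The regularity theory of Ma, Trudinger and Wang \cite{MTW}, \cite{TW} is not available here: Loeper \cite{L} proved that negative sectional curvature violates their condition and produces smooth densities with a discontinuous optimal map. Without the MTW condition, the map is known to be smooth off a closed null set \cite{DF}, and to be smooth everywhere in perturbative situations \cite{CGN}, \cite{W}, \cite{CF}. In particular, Warren \cite{W} used log-concavity of the target to treat Gaussians cut off to small balls. He asked for a result on complete Gaussians in the spirit of Caffarelli's theorem \cite{C}, which says that the Euclidean optimal map from $e^{-b|x|^2/2}$ to $e^{-W}$ is a contraction when $D^2W\geq b$.

Caffarelli's theorem has many Euclidean extensions; see \cite{KM}, \cite{FGP}, and the recent \cite{G}. Less is known for optimal maps in the presence of curvature. There are obstructions on the half-sphere \cite{FFGZ} and a perturbative result near the round sphere \cite{GS}. The Lipschitz maps on manifolds constructed in \cite{FMS} are not the optimal ones. We know of no earlier contraction theorem, or nonperturbative theorem giving regularity everywhere, for the cost $d^2/2$ in negative curvature. We prove such theorems on $\HH$, and show that their hypotheses have the right order.

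Fix $o\in\HH$ and put
\[
r=d(o,\cdot),\qquad \zeta=\log\cosh r .
\]
Our model source is the probability measure $\mu_{b,o}$ with density proportional to $e^{-b\zeta}$, where $b\geq n+1$. It has two features of the Gaussian: $0<\nabla^2\zeta\leq1$, and the nearest point projection to a geodesic through $o$ is independent of the distance to that geodesic.

The target is a probability measure $\nu=e^{-W}d\mathrm{vol}$, where $W$ is lower semicontinuous with values in $(-\infty,\infty]$. Thus restrictions to convex sets are allowed. By $\nabla^2W\geq\alpha$ we mean that $W(\gamma(t))-\alpha t^2/2$ is convex along unit speed geodesics. All our measures have finite second moments, so the optimal map exists and is unique almost everywhere \cite{McC}, \cite{FF}. We call it a \emph{regular contraction} if it is $1$-Lipschitz and if, whenever $W$ is finite and smooth, it is a smooth diffeomorphism of $\HH$.

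\begin{theorem}\label{T1}
Let $b\geq n+1$.
\begin{itemize}
\item[(i)] If $\nabla^2W\geq b+2(n-1)$, there is a point $o$ such that the optimal map from $\mu_{b,o}$ to $\nu$ is a regular contraction fixing $o$.
\item[(ii)] If $W$ is even with respect to a given point $o$ and $\nabla^2(W-b\zeta)\geq2(n-1)$, the same conclusion holds for that point.
\end{itemize}
\end{theorem}

\begin{remark}
There is no smallness assumption, no upper bound on $\nabla^2W$, and no bound on the ratio of the densities or on the distance traveled. In curvature $-\epsilon^2$ the condition in (i) becomes $\nabla^2W\geq b+2(n-1)\epsilon^2$, for the source $(\cosh\epsilon r)^{-b/\epsilon^2}$. As $\epsilon\to0$ this is Caffarelli's condition.
\end{remark}

In the next two theorems $o$ is prescribed, no symmetry is assumed, and $D$ is the distance from $o$ to the minimum point of $W$. In the statements, $C$ is an absolute constant.

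\begin{theorem}\label{T2}
If $b\geq n+1$ and $\nabla^2W\geq Cb\,e^{2D}$, then the optimal map from $\mu_{b,o}$ to $\nu$ is a regular contraction.
\end{theorem}

\begin{theorem}\label{T3}
Let $\lambda>0$ and $K=C(\lambda+n^2/\lambda)e^{8D}$. If $W-Kr^2/2$ is convex, then the optimal map from the Gaussian $e^{-\lambda r^2/2}$ to $\nu$ is a regular contraction. In particular, for any points $x_0,y_0$, the optimal map between the normalized complete Gaussians
\[
e^{-\lambda d(x,x_0)^2/2}\quad\text{and}\quad e^{-\lambda' d(y,y_0)^2/2}
\]
is a smooth diffeomorphism once $\lambda'\geq 2C(\lambda+n^2/\lambda)e^{13d(x_0,y_0)}$.
\end{theorem}

In Euclidean space, the distance between the centers plays no role, and $D^2W\geq\alpha$ gives the Lipschitz constant $\sqrt{b/\alpha}$ for every $\alpha>0$. Neither fact survives in $\HH$. Up to absolute constants, the threshold for contraction is also the threshold for continuity.

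\begin{theorem}\label{T4}
Let $T$ be the optimal map from $\mu_{b,o}$ to $\nu$.
\begin{itemize}
\item[(i)] If $n\leq\alpha\leq b/C$, there is an even $W$ with $\nabla^2W\geq\alpha$ for which $T$ has no continuous representative.
\item[(ii)] If $b\geq2n+2$, $D\geq5$ and $1\leq\alpha\leq10^{-7}be^{2D}$, there is a $W$ with $\nabla^2W\geq\alpha$, minimized at distance $D$ from $o$, for which $T$ has no continuous representative.
\item[(iii)] If $0\leq\kappa<n-1$ and $b$ is large, there is an even $W$ with $\nabla^2(W-b\zeta)\geq\kappa$ for which $T$ is not $1$-Lipschitz.
\end{itemize}
\end{theorem}

\begin{remark}
The best constant in Theorem \ref{T1}(ii) therefore lies between $n-1$ and $2(n-1)$. We do not determine it. The exponents in Theorem \ref{T3} are not optimized, and that theorem does not cover Gaussians with equal variances and distinct centers.
\end{remark}

\subsection{Proof Heuristic}

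Write the inverse of the optimal map as $S=\exp\nabla\psi$. If $\psi$ is convex, the optimal map is a contraction and the equation for $\psi$ is locally uniformly elliptic. (In Euclidean space this reformulation is used in \cite{FGP}.) So we deform the data and show that the smallest eigenvalue of $\nabla^2\psi$ never reaches zero.

When the equation is differentiated twice in a direction $v$, the MTW tensor appears contracted with $\nabla^2\psi\,v$. If $v$ is a null direction of $\nabla^2\psi$, that term is absent. Curvature still enters, because the gradient of a convex function on $\HH$ must bend toward a geodesic along which the function is flat. The bending produces a bad term in the Jacobian and a good term in the source density. We bound these by $n+1$ and $b$ times the same function of the distance traveled. What remains is twice the Ricci curvature.

Third derivatives are handled as in the convexity principles of \cite{CFr}, \cite{ALL}, \cite{BG}. To avoid working at infinity, we solve on a ball with the boundary condition $|\nabla\psi|=P$, which also preserves convexity. The boundary argument is modeled on that of Urbas \cite{U}.

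\section{Calculations}

The curvature tensor is $R(\xi,\eta)\chi=\langle\xi,\chi\rangle\eta-\langle\eta,\chi\rangle\xi$. For a smooth function $\psi$ we write
\begin{gather*}
p=\nabla\psi=\ell\omega,\quad |\omega|=1,\quad \ell\geq0,\qquad X=\nabla^2\psi,\qquad S(y)=\exp_yp,\\
a=\ell\coth\ell,\qquad A(p)=aI-(a-1)\,\omega\otimes\omega,\qquad G=X+A(p).
\end{gather*}
Here $A(p)\geq I$ is the Hessian at $y$ of $c(x,\cdot)$, for $x=S(y)$. Solving the Jacobi equation gives
\[
\log\det dS=\Phi:=\log\det G+(n-1)\log\frac{\sinh\ell}{\ell}.
\]
For a source $e^{-V}$ the transport equation is
\begin{equation}\label{eq}
\Phi=V(S)-W+k,
\end{equation}
where $k$ is a constant. The Ricci identity gives
\begin{equation}\label{ricci}
\nabla^2(\ell^2/2)(\xi,\xi)=|X\xi|^2+(\nabla_pX)(\xi,\xi)-|\xi\wedge p|^2 .
\end{equation}
Put $E(\ell)=\ell-e^{-\ell}\sinh\ell$ and $\dot a=da/d\ell$. We will use the elementary relations
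\begin{equation}\label{elem}
\begin{gathered}
\ell\leq a\leq1+\ell,\qquad 0\leq\dot a\leq 1,\qquad \ell\dot a\leq a,\qquad \max(0,\ell-\tfrac12)\leq E\leq\ell,\\
E-(a-1)=e^{-\ell}\cosh\ell\;\frac{\ell\dot a}{a}\geq\frac{\ell\dot a}{2a}.
\end{gathered}
\end{equation}

Given a unit vector $v$ at $y$, let $\gamma(t)=\exp_ytv$. Primes denote derivatives along $\gamma$ at $t=0$, in a parallel frame. Put $\xi^\perp=\xi-\langle\xi,v\rangle v$, and write $v=v_1\omega+v_2\tau$ with $\tau$ a unit vector orthogonal to $\omega$. If $p=0$ take $\omega=v$. Then
\begin{equation}\label{pperp}
p^\perp=\ell v_2(v_2\omega-v_1\tau).
\end{equation}

\begin{lemma}\label{jac}
Suppose $X\geq0$ near $y$ and $Xv=0$ at $y$. Then $p'=0$, $p''=-p^\perp$, and
\[
\Phi''\geq-2(n-1)-(n+1)E(\ell)v_2^2 .
\]
\end{lemma}

\begin{proof}
First, $p'=Xv=0$. Fix vectors $\xi,\eta$ at $y$. Let $\gamma_s$ be the geodesic starting at $\exp_ys\xi$ whose velocity is the parallel transport of $v+s\eta$, and let $f(s,t)=\psi(\gamma_s(t))$. The function $s\mapsto f_{tt}(s,0)$ is nonnegative and vanishes at $s=0$. Hence $f_{stt}=0$ and $f_{sstt}\geq0$ at the origin.

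The field $J=\partial_s\gamma_s|_{s=0}$ has $J(0)=\xi$, $J'=\eta$, $J''=\xi^\perp$. Since $f_s=\langle p,J\rangle$, the first condition reads $\langle p'',\xi\rangle+\langle p,\xi^\perp\rangle=0$. So $p''=-p^\perp$.

Next, $f_{ss}=X(J,J)+\langle p,Z\rangle$, where $Z=\nabla_s\partial_s\gamma_s|_{s=0}$ and $Z(0)=0$. Differentiate the Jacobi equation in $s$. Since $\nabla R=0$, the Bianchi identity gives $Z''=-4R(\xi,v)\eta$. Thus $f_{sstt}\geq0$ says
\[
X''(\xi,\xi)+4X'(\xi,\eta)+2X(\eta,\eta)+2X(\xi,\xi^\perp)+4\langle M\xi,\eta\rangle\geq0,
\]
where $M\xi=\langle\xi,p\rangle v-\langle v,p\rangle\xi$. We have $G'=X'$ and $G''=X''-dA[p^\perp]$. Substitute these, and use $2A(\eta,\eta)-4\langle M\xi,\eta\rangle\geq-2A^{-1}(M\xi,M\xi)$, to get
\begin{equation}\label{GB}
G''(\xi,\xi)+4G'(\xi,\eta)+2G(\eta,\eta)+2G(\xi,\xi^\perp)\geq B(\xi),
\end{equation}
where
\[
B(\xi)=-dA[p^\perp](\xi,\xi)+2A(\xi,\xi^\perp)-2A^{-1}(M\xi,M\xi).
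\]
Write $\xi=\xi_1\omega+\xi_2\tau+\xi_3$ with $\xi_3\perp\omega,\tau$, and let $\xi_*=v_2\xi_1-v_1\xi_2$. By \eqref{pperp},
\begin{align*}
dA[p^\perp](\xi,\xi)&=\ell\dot a\,v_2^2(\xi_2^2+|\xi_3|^2)+2(a-1)v_1v_2\xi_1\xi_2,\\
A(\xi,\xi^\perp)&=\xi_*(v_2\xi_1-av_1\xi_2)+a|\xi_3|^2,\\
M\xi&=\ell(\xi_*\tau-v_1\xi_3).
\end{align*}
Therefore
\begin{align*}
B(\xi)={}&2\Big(a-\frac{\ell^2}{a}\Big)(\xi_*^2+v_1^2|\xi_3|^2)+(2a-\ell\dot a)v_2^2|\xi_3|^2\\
&-v_2^2\big(2(a-1)\xi_1^2+\ell\dot a\,\xi_2^2\big),
\end{align*}
and the first line is nonnegative by \eqref{elem}.

Now take $\eta=-G^{-1}G'\xi$ in \eqref{GB} and sum over a $G$-orthonormal basis of vectors $\xi$. The map $\xi\mapsto\xi^\perp$ has trace $n-1$, and $G^{-1}\leq A^{-1}$. So
\[
\tr(G^{-1}G'')-2\tr\big((G^{-1}G')^2\big)+2(n-1)\geq-v_2^2\Big(2(a-1)+\frac{\ell\dot a}{a}\Big).
\]
The left side is at most $(\log\det G)''+2(n-1)$. Also $(\log(\sinh\ell/\ell))''=-(a-1)v_2^2$ by \eqref{pperp}. Hence
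\[
\Phi''\geq-2(n-1)-v_2^2\Big((n+1)(a-1)+\frac{\ell\dot a}{a}\Big),
\]
and the last relation in \eqref{elem} finishes the proof.
\end{proof}

For a function $V$ and arbitrary $(y,p,v)$, define
\[
\DD V=\frac{d^2}{dt^2}\Big|_{t=0}V\Big(\exp_{\gamma(t)}\big(p-\tfrac{t^2}{2}p^\perp\big)\Big)+(n+1)E(\ell)v_2^2,
\]
again in a parallel frame. Note that $\DD$ commutes with convex combinations. Differentiating \eqref{eq} twice gives the following.

\begin{corollary}\label{interior}
Let $\psi$ be a smooth convex solution of \eqref{eq} near $y$. If
\begin{equation}\label{cond}
\nabla^2W(v,v)>\DD V(y,\nabla\psi(y),v)+2(n-1)\qquad\text{for all unit }v,
\end{equation}
then $\nabla^2\psi(y)>0$.
\end{corollary}

To estimate $\DD V$, put $x=\exp_yp$ and
\[
\Gamma=\frac{\cosh r(y)\cosh\ell}{\cosh r(x)} .
\]

\begin{lemma}\label{source}
Let $b\geq n+1$ and $\lambda>0$, and suppose $\Gamma\leq\Gamma_0$ with $\Gamma_0\geq1$. Then, with Hessians evaluated at $y$,
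\begin{align}
\DD(b\zeta)&\leq b\,\Gamma_0^2\,\nabla^2\zeta(v,v),\label{S1}\\
\DD(b\zeta)&\leq4b\,\Gamma_0,\label{S2}\\
\DD(\lambda r^2/2)&\leq12(\lambda+n^2/\lambda)\,\Gamma_0^4\,\nabla^2(r^2/2)(v,v).\label{S3}
\end{align}
\end{lemma}

\begin{proof}
Let $q_0=\cosh r(y)$, and let $q$ be the gradient of $\cosh r$ at $y$, with components $q_1=\langle q,\omega\rangle$ and $q_2=\langle q,\tau\rangle$. Then $q_0^2-|q|^2=1$, so $m:=q_0^2-q_1^2-q_2^2\geq1$. Since $\nabla^2\cosh r=(\cosh r)I$,
\[
u:=\cosh r(x)=q_0\cosh\ell+q_1\sinh\ell,
\]
and along $\gamma$ we have $q_0'=\langle q,v\rangle$ and $q'=q_0v$. Put $w=q_0\sinh\ell+q_1\cosh\ell$, so that $u^2-w^2=q_0^2-q_1^2$. Along the curve in the definition of $\DD$, using \eqref{pperp},
\begin{align*}
u'&=v_1w+v_2q_2\cosh\ell,\\
u''&=u+2v_1v_2q_2\sinh\ell-v_2^2(\ell w+q_1\sinh\ell).
\end{align*}
So $\zeta=\log u$ satisfies, along that curve,
\begin{align}
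u^2\zeta''&=v_1^2(q_0^2-q_1^2)-2v_1v_2q_1q_2+v_2^2\big(uq_0\cosh\ell-q_2^2\cosh^2\ell-\ell wu\big)\label{z1}\\
&=(v_1q_2-v_2q_1)^2+m(1+v_2^2\sinh^2\ell)-v_2^2u(\ell w-q_1\sinh\ell).\label{z2}
\end{align}
Setting $\ell=0$ shows that $\zeta_{vv}:=\nabla^2\zeta(y)(v,v)$ is given by $q_0^2\zeta_{vv}=(v_1q_2-v_2q_1)^2+m$.

We claim that $\ell w-q_1\sinh\ell\geq E(\ell)u$. Both sides are affine in $q_1\in[-q_0,q_0]$. At $q_1=q_0$ there is equality. At $q_1=-q_0$ the inequality reduces to $\sinh2\ell\geq2\ell$. This proves the claim, and \eqref{z2} now gives
\begin{equation}\label{z3}
\zeta''\leq\Gamma^2\zeta_{vv}\big(\operatorname{sech}^2\ell+v_2^2\tanh^2\ell\big)-v_2^2E(\ell).
\end{equation}
Since $b\geq n+1$, \eqref{S1} follows.

For \eqref{S2}, note that $q_2^2\leq q_0^2-q_1^2\leq u^2$ and $|q_1|\leq q_0\leq\Gamma u$. Also
\[
\ell(u-w)=\ell e^{-\ell}(q_0-q_1)\leq q_0\leq\Gamma u .
\]
Thus \eqref{z1} gives $\zeta''\leq1+3\Gamma-v_2^2\ell$, which implies \eqref{S2}.

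For \eqref{S3}, write $r^2/2=g(\zeta)$. Then $dg/d\zeta=r\coth r$ and $0\leq d^2g/d\zeta^2\leq1$. Let $\Theta=\nabla^2(r^2/2)(y)(v,v)$. We have $\Theta\geq1$ and $\Theta\geq(r\coth r)(y)\,\zeta_{vv}$. Since $r\coth r$ is $1$-Lipschitz and $\zeta_{vv}\leq1$,
\[
(r\coth r)(x)\,\zeta_{vv}\leq\Theta+\ell .
\]
Moreover $|\zeta'|\leq1+\Gamma$, and $r(x)\geq\ell-\log2\Gamma_0\geq\ell-\Gamma_0$. Using \eqref{z3}, \eqref{elem} and $\ell\operatorname{sech}^2\ell\leq1$, we find
\begin{align*}
\DD(\lambda r^2/2)&\leq7\lambda\Gamma_0^2\Theta+v_2^2\big(\lambda\Gamma_0^2\ell+(n+1)E-\lambda E\,r(x)\big)\\
&\leq7\lambda\Gamma_0^2\Theta+v_2^2\big((3\lambda\Gamma_0^2+n+1)\ell-\lambda\ell^2\big).
\end{align*}
The last bracket is at most $5\lambda\Gamma_0^4+2n^2/\lambda$.
\end{proof}

\subsection{Cost-convexity}

Let $\Omega=B(y_0,R)$ with $R\geq1$, let $\nn$ be its outer normal, and let $P>2R+1$. We consider data $(V,W)$ in a compact subset $\mathcal F$ of $C^\infty(\HH)\times C^\infty(\bar\Omega)$, for which, with a uniform constant $C_0$,
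\begin{equation}\label{growth}
V\geq(n+1)\,d(\cdot,y_0)-C_0,\qquad|\nabla V|\leq C_0(1+d(\cdot,y_0)).
\end{equation}
The auxiliary problem is to find $(\psi,k)$ with
\begin{equation}\label{bvp}
\Phi=V(S)-W+k\ \text{ in }\Omega,\qquad|\nabla\psi|=P\ \text{ on }\partial\Omega,\qquad\psi(y_0)=0 .
\end{equation}
A solution $\psi\in C^\infty(\bar\Omega)$ is \emph{admissible} if $\nabla^2\psi>0$ on $\bar\Omega$. Let $\nu_\Omega$ be the probability measure on $\Omega$ proportional to $e^{-W}$.

\begin{lemma}\label{cconv}
Let $\psi$ be admissible.
\begin{itemize}
\item[(a)] We have $\ell\leq P$. On $\partial\Omega$, $Xp=\sigma\nn$ with $\sigma>0$, and $\langle p,\nn\rangle>0$.
\item[(b)] For $x\in\HH$ let $T(x)$ minimize $\psi+c(x,\cdot)$ on $\bar\Omega$. Then $T$ is $1$-Lipschitz, its graph is $c$-cyclically monotone, $T\circ S=\mathrm{id}$, and $S(\Omega)\supset B(y_0,P-R)$.
\item[(c)] $T$ pushes the normalized restriction of $e^{-V}$ to $S(\Omega)$ onto $\nu_\Omega$, and
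\[
e^k=\int_{S(\Omega)}e^{-V}\Big/\int_\Omega e^{-W}.
\]
\item[(d)] The minimum point $z$ of $\psi$ lies in $\Omega$ and is fixed by $T$. For any center $o$, and any $y\in\bar\Omega$ with $p=\nabla\psi(y)$,
\begin{equation}\label{Gamma}
\Gamma\leq e^{2d(o,z)} .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
(a) The gradient $Xp$ of $\ell^2/2$ vanishes only where $p=0$, so $\ell$ is largest on $\partial\Omega$, where it is constant. There $Xp=\sigma\nn$ with $\sigma\geq0$, and $\sigma\langle p,\nn\rangle=X(p,p)>0$.

(b) The function $\psi+c(x,\cdot)$ is strictly convex, and $y$ is a critical point of it when $x=S(y)$. So $T$ is well defined and $T\circ S=\mathrm{id}$. Cyclical monotonicity follows from the minimizing property.

Let $y_i=T(x_i)$ and $p_i=\exp_{y_i}^{-1}x_i$. Then $p_i$ is a subgradient of $\psi|_{\bar\Omega}$ at $y_i$, so
\[
\langle p_1,\exp_{y_1}^{-1}y_2\rangle+\langle p_2,\exp_{y_2}^{-1}y_1\rangle\leq0 .
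\]
Thus the convex function $t\mapsto d(\exp_{y_1}tp_1,\exp_{y_2}tp_2)$ has nonnegative derivative at $t=0$, and $d(y_1,y_2)\leq d(x_1,x_2)$.

If $y=T(x)\in\partial\Omega$, then $\exp_y^{-1}x=p+t\nn$ with $t\geq0$, which has length at least $P$ by (a). This is impossible for $x\in B(y_0,P-R)$. For such $x$ the minimum is interior, and $x=S(y)$.

(c) This is the change of variables formula.

(d) By (a), $z$ is interior, so $S(z)=z$. Convexity gives $\langle p,\exp_y^{-1}z\rangle\leq0$. By the law of cosines, $\cosh d(x,z)\geq\cosh\ell\cosh d(y,z)$. Replacing $z$ by $o$ changes each of $\cosh d(x,z)$ and $\cosh d(y,z)$ by a factor at most $e^{d(o,z)}$.
\end{proof}

\subsection{Obliqueness}

\begin{lemma}\label{oblique}
There is $P_0=P_0(\mathcal F,\Omega)>2R+1$ with the following property. For each $P>P_0$ there is $\delta>0$ such that every admissible solution with data in $\mathcal F$ satisfies
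\[
|k|+\|X\|\leq\delta^{-1}\ \text{ in }\Omega,\qquad \sigma\geq\delta,\quad\langle p,\nn\rangle\geq\delta\ \text{ on }\partial\Omega .
\]
\end{lemma}

\begin{proof}
In this proof $C$ depends on $\mathcal F$ and $\Omega$, but not on $P$. Since $S(\Omega)\supset\Omega$, Lemma \ref{cconv}(c) gives $|k|\leq C$. As $\ell\leq P$, the equation bounds $\det G$ above. Since $G\geq I$, it follows that $\|G\|$ and $\|X\|$ are bounded in terms of $P$.

Let $L$ be the linearization of $\Phi-V(S)$ at $\psi$. It has principal part $G^{ij}\nabla_{ij}$ and no zeroth order term. Differentiate \eqref{eq} in the direction $p$ and use \eqref{ricci}. This gives
\[
L(\ell^2/2)=\tr(G^{-1}X^2)-\ell^2\tr\big(G^{-1}(I-\omega\otimes\omega)\big)+\ell\,\partial_\ell V(\exp_y\ell\omega)-\langle\nabla W,p\rangle .
\]
Using $G^{-1}\leq A^{-1}$ and \eqref{growth}, we get
\[
L(\ell^2/2)\geq\frac{\|X\|^2}{\|X\|+a}-C(1+\ell)^2 .
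\]
On the other hand, the equation and \eqref{growth} give
\[
(\|X\|+a)^n\geq\det G\geq e^{(n+1)\ell-(n-1)\ell-C}=e^{2\ell-C}.
\]
So there is $P_0$ such that $L(\ell^2/2)\geq1$ wherever $\ell\geq P_0$.

Fix $P>P_0$. The coefficients of $L$ are now bounded. Choose $\epsilon>0$ with $\epsilon|L\,d(\cdot,y_0)^2|<1$ and $2\epsilon R^2<P^2-P_0^2$. The function
\[
\tfrac12(\ell^2-P^2)+\epsilon\big(R^2-d(\cdot,y_0)^2\big)
\]
vanishes on $\partial\Omega$. Wherever it is positive we have $\ell>P_0$, so it is a strict subsolution there. Hence it is nonpositive, and its normal derivative gives $\sigma\geq2\epsilon R$. Finally,
\[
\sigma^2=|Xp|^2\leq\|X\|\,X(p,p)=\|X\|\,\sigma\langle p,\nn\rangle,
\]
which bounds $\langle p,\nn\rangle$ below.
\end{proof}

\subsection{Boundary Estimate}

\begin{lemma}\label{boundary}
Suppose $\psi\in C^3(\bar\Omega)$ is convex, and that on $\partial\Omega$ we have $\ell=P$, $Xp=\sigma\nn$ with $\sigma>0$, and $\langle p,\nn\rangle>0$. Then $X>0$ on $\partial\Omega$.
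\end{lemma}

\begin{proof}
Suppose $Xv=0$ at a boundary point, with $|v|=1$. Then $\sigma\langle\nn,v\rangle=X(p,v)=0$, so $v$ is tangential. Differentiating $\ell^2=P^2$ twice along the boundary gives $\nabla^2(\ell^2/2)(v,v)=\sigma\coth R$. By \eqref{ricci},
\[
(\nabla_pX)(v,v)=\sigma\coth R+|v\wedge p|^2>0 .
\]
So $X(v,v)$ becomes negative in the direction $-p$. That direction points into $\Omega$, a contradiction.
\end{proof}

The next statement collects what is needed for the method of continuity.

\begin{proposition}\label{cont}
Fix $\mathcal F$ and $P>P_0$.
\begin{itemize}
\item[(a)] Admissible solutions are unique. The set of data admitting one is relatively open in $\mathcal F$, and $z$ depends continuously on the data.
\item[(b)] Any sequence of admissible solutions has a subsequence converging in $C^\infty(\bar\Omega)$, together with its data, its constants $k$ and its minimum points, to a convex solution $\psi$ with a minimum point $z\in\Omega$. The bound \eqref{Gamma} holds for the limit. If \eqref{cond} holds at every $y\in\Omega$, then $\psi$ is admissible.
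\end{itemize}
\end{proposition}

\begin{proof}
(a) The difference $\varphi$ of two admissible solutions solves a linear elliptic equation $\tilde L\varphi=k_1-k_2$ with no zeroth order term. It also satisfies the oblique condition $\langle p_1+p_2,\nabla\varphi\rangle=0$. By the strong maximum principle and Hopf's lemma, $\varphi=0$ and $k_1=k_2$.

The same argument shows that the linearization
\[
(\varphi,\dot k)\mapsto\big(L\varphi-\dot k,\ \langle p,\nabla\varphi\rangle|_{\partial\Omega},\ \varphi(y_0)\big)
\]
is injective. It is Fredholm of index zero on H\"older spaces \cite[\S6.7]{GT}. The implicit function theorem and Schauder theory give openness and continuous dependence. The point $z$ is a nondegenerate minimum, so it moves continuously.

(b) The equation is concave in $X$. By Lemma \ref{oblique}, the solutions are bounded in $C^2(\bar\Omega)$, and on them the problem is uniformly elliptic and uniformly oblique. In this situation the estimate of Lieberman and Trudinger \cite{LT} bounds the $C^{2,\theta}(\bar\Omega)$ norm for some $\theta>0$, and Schauder theory bounds all higher norms. The limit point $z$ is interior because $\nabla\psi(z)=0$. The bounds of Lemma \ref{oblique} pass to the limit, so Lemma \ref{boundary} gives $X>0$ on $\partial\Omega$. Corollary \ref{interior} gives $X>0$ in $\Omega$.
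\end{proof}

\section{Proof of Theorem \ref{T1}}

We first solve \eqref{bvp}, assuming that $W$ is smooth and satisfies the hypothesis with strict inequality. Let $y_0$ be its minimum point and $\Omega=B(y_0,R)$. Put
\[
W_0=\tfrac12K_0\,d(\cdot,y_0)^2,\qquad K_0>be^{8R}+2(n-1),\qquad W_s=(1-s)W_0+sW .
\]
Let $\mathcal F$ contain the pairs $(b\zeta,W_s)$ with $s\in[0,1]$ and center $o\in\bar\Omega$. This family does not depend on $P$, which we take large.

\subsection{The radial solution}

Let $s=0$ and $o=y_0$. Regard $V=b\zeta$ and $W_0$ as functions of the radius. Let $S:[0,R]\to[0,R+P]$ be the increasing bijection with
\[
\log S'=k-W_0(\rho)+V(S)+(n-1)\log\frac{\sinh\rho}{\sinh S},
\]
where primes now denote $d/d\rho$. It extends to a smooth odd function, and $\psi'=S-\rho$ defines a smooth radial solution of \eqref{bvp}.

Since $W_0-V$ is increasing, the ratio of the normalized target density to the normalized source density is decreasing. Hence $S'(0)>1$, and $S>\rho$ for $\rho>0$. Also $S'(R)>1$ for large $P$, because $b>n-1$. At an interior minimum of $S'$ with $S'\leq1$ we would have
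\[
0\leq(\log S')''=-K_0+V''(S)S'^2-\frac{n-1}{\sinh^2\rho}+\frac{(n-1)S'^2}{\sinh^2S}\leq-K_0+b<0 .
\]
So $S'>1$ everywhere, and $\psi$ is admissible.

\subsection{Continuation}

In case (ii), $y_0=o$, and we keep this center fixed. By uniqueness, the admissible solution for $W_s$ is even, so $z=o$ and $\Gamma\leq1$. By \eqref{S1},
\[
\DD V+2(n-1)\leq\nabla^2(b\zeta)(v,v)+2(n-1)<\nabla^2W_s(v,v).
\]
Proposition \ref{cont} shows that the set of $s$ with an admissible solution is open and closed. It contains $0$, hence also $1$.

In case (i) we must find the center as well. Let $\mathcal U$ be the set of $(s,o)\in[0,1]\times\bar\Omega$ with an admissible solution. It is relatively open, and $z=z(s,o)\in\Omega$ is continuous on it.

When $s=0$, \eqref{S1} and \eqref{Gamma} give $\DD V\leq be^{8R}$, so \eqref{cond} holds for every center in $\bar\Omega$. Continuing from the radial solution, we find $\{0\}\times\bar\Omega\subset\mathcal U$. Identify $\bar\Omega$ with a Euclidean ball by normal coordinates. Since $z(0,\cdot)$ maps $\bar\Omega$ into $\Omega$, the map $o\mapsto o-z(0,o)$ has Brouwer degree one.

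The set $\{(s,o)\in\mathcal U:z(s,o)=o\}$ is a compact subset of $\mathcal U\cap([0,1]\times\Omega)$. Indeed, a limit of the corresponding solutions has $z=o$, so $\Gamma\leq1$ and $\DD V\leq b$. Then \eqref{cond} holds, and the limit is admissible by Proposition \ref{cont}(b). By homotopy invariance, the degree of $o\mapsto o-z(s,o)$ on the slice $\{o\in\Omega:(s,o)\in\mathcal U\}$ is independent of $s$. So at $s=1$ there is an admissible solution with $z=o$.

\subsection{Passing to the limit}\label{limit}

We describe this step so that it also applies to Theorems \ref{T2} and \ref{T3}. In each case $W=U+F$, where $U$ is $0$, $b\zeta$ or $Kr^2/2$, and the hypothesis is $\nabla^2F\geq\kappa$ for some $\kappa\geq0$.

If $W$ is finite and smooth, let $W_j=W+d(\cdot,y_0)^2/j$. In general, let
\[
F^\epsilon(y)=\inf_{y'}\big\{F(y')+d(y,y')^2/2\epsilon\big\}.
\]
This is finite and increases to $F$ as $\epsilon\to0$. Along two geodesics with speeds $L_1,L_2$, the second derivative of $d^2/2$ is at least $(L_1-L_2)^2$. It follows that $\nabla^2F^\epsilon\geq\kappa/(1+\epsilon\kappa)$. Average $F^\epsilon$ over isometries close to the identity, symmetrize in the even case, and add $U$ and a small multiple of $d(\cdot,y_0)^2$.

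In this way we obtain smooth functions $W_j$ satisfying the hypothesis strictly. Their minimum points $y_j$ converge to $y_0$, by monotone convergence and uniform convexity. With suitable $R_j\to\infty$, the normalized measures $\nu_j\propto e^{-W_j}$ on $\Omega_j=B(y_j,R_j)$ converge to $\nu$ in total variation.

Take admissible solutions $\psi_j$ with $P_j-R_j\to\infty$, and let $S_j,T_j,z_j$ be as in Lemma \ref{cconv}. The points $z_j$ are bounded. This is clear in case (ii). In case (i), $T_j$ maps $B(z_j,1)$ into itself, so $\nu_j(B(z_j,1))\geq\mu_{b,o}(B(o,1))$, and the $\nu_j$ are tight.

Along a subsequence the centers converge, and $T_j$ converges locally uniformly to a $1$-Lipschitz map $T$ fixing $\lim z_j$. By Lemma \ref{cconv}(b), the truncated sources converge in total variation to the full source. So $T$ pushes the source to $\nu$. Its graph is $c$-cyclically monotone and its cost is finite, so it is the optimal map \cite[Theorem 5.10]{V}.

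Now let $W$ be finite and smooth. We claim that $|\nabla\psi_j|$ is locally bounded. Otherwise it tends to infinity at a bounded sequence of points. At each of these points consider the cone of length one whose directions make angle at most $\pi/3$ with $\nabla\psi_j$. By convexity, $|\nabla\psi_j|\to\infty$ uniformly on these cones. Their $\nu_j$-measures are bounded below, while their images under $S_j$ escape to infinity. This contradicts tightness of the sources.

The constants $k_j$ are bounded by Lemma \ref{cconv}(c). So $G\geq I$ and the equation give local bounds on $\nabla^2\psi_j$. By the interior Evans--Krylov and Schauder estimates \cite[Chapters 6, 17]{GT}, a subsequence converges locally smoothly to a convex function $\psi$. The map $S=\exp\nabla\psi$ is a smooth local diffeomorphism with $T\circ S=\mathrm{id}$. For each $x$ we have $x=S_j(T_j(x))$ for large $j$, so $S\circ T=\mathrm{id}$ as well. This proves Theorem \ref{T1}. \qed

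\section{Theorems \ref{T2} and \ref{T3}}

By Section \ref{limit}, it is enough to take $W$ smooth and to solve \eqref{bvp} on $B(y_0,R)$, for all large $P$, with $d(z,y_0)\leq3$. The small change in $D$ caused by the approximation is absorbed in the constant $C$. Let
\[
\Lambda=b\quad\text{in Theorem \ref{T2}},\qquad \Lambda=\lambda+n^2/\lambda,\quad b=n+1\quad\text{in Theorem \ref{T3}}.
\]
In both cases $\Lambda\geq b\geq n+1$. Put $D_1=\max(D,3)$. The hypotheses give $\nabla^2W\geq\alpha$ with $\alpha>2\Lambda(4+D_1)^2$.

The sources we use are $b\zeta$, and in Theorem \ref{T3} also its convex combinations with $\lambda r^2/2$, with a variable center $o'$ in a bounded set. We add these data to $\mathcal F$ before choosing $P$.

\begin{lemma}\label{locate}
If an admissible solution for such a source has $o'=z$ or $d(o',y_0)\leq D_1$, then $d(z,y_0)<3$.
\end{lemma}

\begin{proof}
Let $s_n$ be the area of the Euclidean unit sphere. Then
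\[
\int e^{-b\zeta}\leq s_n,\qquad\int e^{-\lambda r^2/2}\leq s_ne^{n^2/2\lambda},\qquad \mathrm{vol}\,B(z,1)\geq s_n/n .
\]
Normalize both model potentials to have total mass one. By H\"older's inequality their convex combinations have mass at most one. Since $T$ maps $B(z,1)\subset S(\Omega)$ into itself,
\[
\nu_\Omega(B(z,1))\geq\int_{B(z,1)}e^{-V}\geq\exp\big(-2\Lambda(1+d(o',z))^2\big).
\]
On the other hand, along each ray from $y_0$ both $W$ and $W-\alpha\rho^2/2$ are nondecreasing in the radius $\rho$. Compare with the part of the ray where $\rho\leq1$. Since $\alpha\geq8n$, for $t\geq2$ we get
\[
\nu_\Omega\{d(\cdot,y_0)\geq t\}\leq n\int_t^\infty e^{-\alpha(\rho^2-1)/2+(n-1)\rho}\,d\rho\leq e^{-\alpha t^2/4}.
\]
If $d(z,y_0)=t+1\geq3$, these two bounds give
\[
\alpha t^2/4\leq2\Lambda(2+D_1+t)^2\leq\tfrac12\Lambda t^2(4+D_1)^2,
\]
contrary to the choice of $\alpha$.
\end{proof}

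\begin{proof}[Proof of Theorem \ref{T2}]
Section 3.2 provides an admissible solution with a center $o_*=z$. By Lemma \ref{locate}, $d(o_*,y_0)<3$. Move the center $o'$ from $o_*$ to $o$ along a geodesic, so that $d(o',y_0)\leq D_1$ throughout. Every admissible solution along this path, and every limit of such solutions, has $d(z,y_0)\leq3$. By \eqref{Gamma},
\[
\Gamma\leq\Gamma_0:=e^{2(D_1+3)}\leq e^{12}e^{2D}.
\]
By \eqref{S2}, $\DD V+2(n-1)\leq6b\Gamma_0$. So \eqref{cond} holds if $C$ is large, and Proposition \ref{cont} continues the solution to $o'=o$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The previous proof gives an admissible solution for the source $(n+1)\zeta$ centered at $o$. Deform this to
\[
V_s=(1-s)(n+1)\zeta+s\lambda r^2/2,\qquad0\leq s\leq1 .
\]
These sources satisfy \eqref{growth} uniformly, and Lemma \ref{locate} again gives $\Gamma\leq\Gamma_0$. By \eqref{S2}, \eqref{S3} and $\nabla^2(r^2/2)\geq I$,
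\[
\DD V_s+2(n-1)\leq13\Lambda\Gamma_0^4\,\nabla^2(r^2/2)(v,v).
\]
So \eqref{cond} holds if $C$ is large, and we reach $s=1$.

For the last assertion take $o=x_0$ and $D=d(x_0,y_0)$. Let $\tilde r$ and $\tilde\zeta$ be the functions $r$ and $\zeta$ centered at $y_0$. We have
\[
\zeta_{vv}=\frac{\cosh^2d(o,\gamma)}{\cosh^2r(y)},
\]
and hence $\zeta_{vv}\leq e^{4D}\tilde\zeta_{vv}$. Therefore
\begin{align*}
\nabla^2(r^2/2)(v,v)&\leq1+(r\coth r)\,\zeta_{vv}\leq1+e^{4D}(\tilde r\coth\tilde r+D)\,\tilde\zeta_{vv}\\
&\leq2e^{5D}\,\nabla^2(\tilde r^2/2)(v,v).
\end{align*}
So $\lambda'\tilde r^2/2-Kr^2/2$ is convex when $\lambda'\geq2e^{5D}K$.
\end{proof}

\section{Counterexamples}

We prove Theorem \ref{T4}. If the optimal map is continuous, then by uniqueness it commutes with every isometry preserving both measures. It also takes values in the support of $\nu$, and for all $x,x'$ it satisfies
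\begin{equation}\label{mono}
c(x,Tx)+c(x',Tx')\leq c(x,Tx')+c(x',Tx).
\end{equation}
We use the Klein coordinates $\exp_o(\rho\omega)\mapsto(\tanh\rho)\,\omega$, in which convex sets are Euclidean convex. Given a geodesic $\gamma$, we write $\gamma(s)$ for the point of $\gamma$ nearest to $x$ and put $h=d(x,\gamma(s))$. Then
\[
\cosh d(x,\gamma(t))=\cosh h\cosh(t-s).
\]

\begin{proof}[Proof of (i)]
Fix a unit vector $e_1$ at $o$, and let $Q$ be the slab on which the first Klein coordinate has modulus at most $\tanh1$. Let $\nu$ be proportional to $e^{-\alpha r^2/2}$ on $Q$, and suppose $T$ is continuous.

Choose a unit vector $\omega$ with $\langle\omega,e_1\rangle=0.7$, and let $B_+$ be the ball of radius $1/20$ about $\exp_o3\omega$. The Klein coordinates and $\exp_o^{-1}$ are $1$-Lipschitz. So $B_+\subset Q\cap B(o,4)$, and $\langle\exp_o^{-1}y,e_1\rangle\geq2$ on $B_+$. For an absolute constant $C_1$ and $\alpha\geq n$, polar coordinates give
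\[
\nu(B_+)\geq e^{-C_1\alpha},\qquad\mu_{b,o}\{r>1/100\}\leq C_1^ne^{-b/C_1}.
\]
If $b\geq C\alpha$, there is therefore a point $x'$ with $r(x')\leq1/100$ and $y'=Tx'\in B_+$.

Let $x=\exp_o(e_1/6)$. By symmetry $y=Tx$ lies on the $e_1$ axis, and so $r(y)\leq1$. Thus
\[
c(x,y)-c(x',y)\geq-\tfrac16-\tfrac2{100}.
\]
By Taylor's formula at $o$, with $a\leq6$,
\[
c(x,y')-c(x',y')\leq-\tfrac26+\tfrac3{36}+\tfrac5{100}.
\]
The second bound is smaller than the first, which contradicts \eqref{mono}.
\end{proof}

\begin{proof}[Proof of (ii)]
Take $y_0$ with $r(y_0)=D$, and let $\gamma$ be a geodesic with $\gamma(0)=y_0$, orthogonal to the segment from $o$ to $y_0$. Let $\Pi$ be the hyperplane orthogonal to $\gamma$ at $y_0$; it contains $o$. Let $\nu_j$ be proportional to $e^{-\alpha d(\cdot,y_0)^2/2}$ on the convex set $\{h\leq1/j\}\cap\bar B(y_0,1)$. These measures converge to the measure $\nu_0$ on $\gamma([-1,1])$ proportional to $e^{-\alpha t^2/2}dt$.

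Suppose that all the optimal maps $T_j$ are continuous. By symmetry $T_j(y_0)\in\Pi$, so $T_j(y_0)\to y_0$. A subsequence of the optimal plans converges to a coupling $\pi$ of $\mu_{b,o}$ and $\nu_0$. Applying \eqref{mono} with $x'=y_0$, we find that on the support of $\pi$
\begin{equation}\label{need}
c(x,\gamma(t))-c(x,y_0)\leq t^2/2 .
\end{equation}

Suppose $h\geq3$ and $4|s|\leq|t|\leq1$, with $t\neq0$. The derivative of $d^2/2$ with respect to $\log\cosh d$ is at least $d$, and $\tanh\rho\geq3\rho/4$ on $[0,1]$. So the left side of \eqref{need} is at least
\[
h\big(\log\cosh(t-s)-\log\cosh s\big)\geq h\int_{|t|/4}^{3|t|/4}\frac{3\rho}{4}\,d\rho=\frac{3h}{16}\,t^2>\frac{t^2}{2}.
\]
It remains to show that this situation has positive probability. Under $\mu_{b,o}$, the mean of $\sinh^2r$ is $n/(b-n-1)\leq1$, and the mean of $\sinh^2d(\cdot,\Pi)$ is $1/(b-n-1)\leq2/b$. Thus, with probability at least $3/4$, both $r\leq2$ and $\sinh d(x,\Pi)\leq4/\sqrt b$. In that event $h\geq D-2\geq3$ and
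\[
|s|\leq\sinh|s|=\frac{\sinh d(x,\Pi)}{\cosh h}\leq\frac{60\,e^{-D}}{\sqrt b}\leq\frac1{32\sqrt\alpha}.
\]
Since $\alpha\geq1$, we also have $|t|\geq1/(8\sqrt\alpha)$ with $\nu_0$-probability at least $3/4$. So \eqref{need} fails with $\pi$-probability at least $1/2$, a contradiction.
\end{proof}

\begin{proof}[Proof of (iii)]
Let $\gamma$ be a geodesic with $\gamma(0)=o$. Let $\nu_j$ be proportional to $e^{-b\zeta-\kappa r^2/2}$ on the Euclidean cylinder of radius $1/j$ about $\gamma$ in Klein coordinates. The volume element in these coordinates is $\cosh^{n+1}r$. So $\nu_j$ converges to the measure $\nu_0$ on $\gamma$ proportional to
\[
(\cosh t)^{-b}f(t)\,dt,\qquad f(t)=(\cosh t)^{n-1}e^{-\kappa t^2/2}.
\]
Suppose that all the optimal maps are $1$-Lipschitz. They fix $o$, so a subsequence converges to a $1$-Lipschitz map $x\mapsto\gamma(t(x))$. The limit pushes $\mu_{b,o}$ to $\nu_0$, satisfies \eqref{mono}, and commutes with the reflection in the hyperplane orthogonal to $\gamma$ at $o$.

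We claim that $|t(x)|\leq|s|$ for almost every $x$. We may assume $s>0$ and $h>0$. Comparing $x$ with its reflection in \eqref{mono} gives $t=t(x)\geq0$. Suppose $t>s$. For $\rho\geq0$ put $\theta(\rho)=t(\gamma(\rho))\in[0,\rho]$. By \eqref{mono},
\[
c(x,\gamma(t))-c(x,\gamma(\theta))\leq(t-\theta)\Big(\frac{t+\theta}{2}-\rho\Big).
\]
If $\theta<s$ for all $\rho$, the right side tends to $-\infty$ while the left side stays bounded. So $\theta(\rho)=s$ for some $\rho\geq s$, and then $d(x,\gamma(t))^2\leq h^2+(t-s)^2$. This is false in a nondegenerate hyperbolic right triangle, and the claim follows.

Under $\mu_{b,o}$ the variable $s$ has density proportional to $(\cosh s)^{-b}$. The claim says in particular that weighting this density by $f$ does not increase the second moment. But $f(s)=1+\frac12(n-1-\kappa)s^2+O(s^4)$ near $0$, and Laplace's method gives
\[
\operatorname{Cov}(s^2,f(s))=(n-1-\kappa)\,b^{-2}+O(b^{-3}).
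\]
This is positive for large $b$, a contradiction.
\end{proof}

\begin{thebibliography}{FFGZ}

\bibitem[ALL]{ALL} O. Alvarez, J.-M. Lasry and P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997).

\bibitem[BG]{BG} B. Bian and P. Guan, \emph{A microscopic convexity principle for nonlinear partial differential equations}, Invent. Math. 177 (2009).

\bibitem[C]{C} L. Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. 214 (2000).

\bibitem[CFr]{CFr} L. Caffarelli and A. Friedman, \emph{Convexity of solutions of semilinear elliptic equations}, Duke Math. J. 52 (1985).

\bibitem[CGN]{CGN} L. Caffarelli, M. Gonz\'alez and T. Nguyen, \emph{A perturbation argument for a Monge--Amp\`ere type equation arising in optimal transportation}, Arch. Ration. Mech. Anal. 212 (2014).

\bibitem[CF]{CF} S. Chen and A. Figalli, \emph{Stability results on the smoothness of optimal transport maps with general costs}, J. Math. Pures Appl. 106 (2016).

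\bibitem[DF]{DF} G. De Philippis and A. Figalli, \emph{Partial regularity for optimal transport maps}, Publ. Math. IH\'ES 121 (2015).

\bibitem[FF]{FF} A. Fathi and A. Figalli, \emph{Optimal transportation on non-compact manifolds}, Israel J. Math. 175 (2010).

\bibitem[FFGZ]{FFGZ} M. Fathi, M. Fradelizi, N. Gozlan and S. Zugmeyer, \emph{Some obstructions to contraction theorems on the half-sphere}, preprint (2024).

\bibitem[FGP]{FGP} M. Fathi, N. Gozlan and M. Prod'homme, \emph{A proof of the Caffarelli contraction theorem via entropic regularization}, Calc. Var. PDE 59 (2020).

\bibitem[FMS]{FMS} M. Fathi, D. Mikulincer and Y. Shenfeld, \emph{Transportation onto log-Lipschitz perturbations}, Calc. Var. PDE 63 (2024).

\bibitem[GS]{GS} Y. Ge and J. Serres, \emph{A generalization of Caffarelli's contraction theorem for nearly spherical manifolds}, preprint.

\bibitem[GT]{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, Springer, 2001.

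\bibitem[G]{G} M. Gw\'o\'zd\'z, \emph{Caffarelli estimates under Lipschitz perturbations}, arXiv:2609.04052 (2026).

\bibitem[KM]{KM} Y.-H. Kim and E. Milman, \emph{A generalization of Caffarelli's contraction theorem via (reverse) heat flow}, Math. Ann. 354 (2012).

\bibitem[LT]{LT} G. Lieberman and N. Trudinger, \emph{Nonlinear oblique boundary value problems for nonlinear elliptic equations}, Trans. Amer. Math. Soc. 295 (1986).

\bibitem[L]{L} G. Loeper, \emph{On the regularity of solutions of optimal transportation problems}, Acta Math. 202 (2009).

\bibitem[MTW]{MTW} X.-N. Ma, N. Trudinger and X.-J. Wang, \emph{Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. 177 (2005).

\bibitem[McC]{McC} R. McCann, \emph{Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. 11 (2001).

\bibitem[TW]{TW} N. Trudinger and X.-J. Wang, \emph{On the second boundary value problem for Monge--Amp\`ere type equations and optimal transportation}, Ann. Sc. Norm. Super. Pisa 8 (2009).

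\bibitem[U]{U} J. Urbas, \emph{On the second boundary value problem for equations of Monge--Amp\`ere type}, J. Reine Angew. Math. 487 (1997).

\bibitem[V]{V} C. Villani, \emph{Optimal Transport: Old and New}, Springer, 2009.

\bibitem[W]{W} M. Warren, \emph{Regularity for a log-concave to log-concave mass transfer problem with near Euclidean cost}, arXiv preprint (2010).

\end{thebibliography}

\end{document}
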